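# Factorized transfer matrices and completeness of the Bethe ansatz for the $\mathbb Z_n$ Belavin model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the spectrum of the periodic $\mathbb Z_n$-symmetric elliptic vertex model of Belavin. The result holds for every $n$, every number of sites, arbitrary (in particular, equal) inhomogeneities, and every crossing parameter of infinite order. The joint eigenvalues of the transfer matrices correspond bijectively, with multiplicities, to the solutions of a single Wronskian equation. The functional relations are derived by a mechanism that also underlies the Ising-type formulation of the six-vertex model due to Bazhanov and Sergeev: an auxiliary line carries two rapidities, and its weights factorize so that one rapidity can be moved without the other. The unknown in the Wronskian equation is a space of theta functions and their derivatives with polynomial coefficients. These spaces form a punctual Quot scheme, whose irreducibility excludes spurious solutions. We also obtain $\mathbf Q$-operators for all lengths.

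## 1. Introduction

The Bethe ansatz replaces the diagonalization of a transfer matrix by equations for a few scalar functions. The completeness problem asks whether every eigenvalue comes from a solution, and every solution from an eigenvalue. For rational $gl(n)$ chains it was settled by Mukhin, Tarasov and Varchenko [1], with the Bethe equations written in Wronskian form; see [2] for superalgebras. Here we consider the elliptic member of the same family, Belavin's model [3]. For $n=2$ it is Baxter's eight-vertex model [4].

The elliptic model has no conserved particle numbers, no reference state and no continuous twist. Its nested Bethe ansatz [5] passes through the vertex-face correspondence [6], and for a generic crossing parameter it requires the number of sites $N$ to be divisible by $n$. Other lengths have been treated by adding an inhomogeneous term to the $TQ$-equation [7]. Wronskian formulae for elliptic solutions of the fusion relations were found in [8], but they do not tell which solutions belong to the vertex model.

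More is known for $n=2$. Completeness is discussed in [9], and for face models in [10]. The Bloch solutions of the $TQ$-equation are studied in [11], separation of variables for odd $N$ in [12], and a Wronskian relation and $Q$-system for the XYZ chain in [13]. Even for $n=2$, Baxter's method of constructing the $\mathbf Q$-operator assumes that an auxiliary matrix is invertible [14]. For $n\ge3$, which is our main concern, we know of no earlier completeness theorem and no $\mathbf Q$-operator.

Our two-rapidity form of the functional relations follows the work of Bazhanov and Sergeev [15]. They rewrite the higher spin six-vertex model as a model with two-spin interactions, in which every line splits into two rapidity lines. The transfer matrix $\mathbf T(y,y')$ then factorizes into a function of $y$ and a function of $y'$, and all functional relations follow. Their infinite trace converges because of a field, which the elliptic model does not admit. The local factorization survives, however, and we use it in two ways. It shows that Baxter's difference equation has only apparent singularities, and it provides an explicit solution of that equation.

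To illustrate the answer, take $n=N=3$. The $27$ states split into nine symmetry sectors, and each sector determines a theta function $\theta(u)$ of order one. Consider the spaces
$$
U=\operatorname{span}\big(\theta,\ D_1\theta,\ (D_1^2+D_2)\theta\big),\qquad D_i=a_iu+b_i\frac d{du},
$$
together with their limit $\operatorname{span}(\theta,u\theta,\theta')$. They form a cone over a twisted cubic. Prescribing the discrete Wronskian of $U$ selects three points of this cone, and these give the three eigenvalues in the sector. In general the cone is replaced by a variety of dimension $N-1$ whose structure depends on $\gcd(n,N)$.

The paper is arranged as follows. Sect. 2 defines the model, and Sect. 3 derives the functional relations from a factorized $L$-operator. The main result is stated in Sect. 4 and proved in Sect. 5. Sect. 6 gives the $\mathbf Q$-operators and the Bethe ansatz, and Sect. 7 treats the homogeneous chain. The auxiliary statements are proved in the Appendices.

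## 2. The Belavin model

### 2.1 The $R$-matrix

Let $n\ge2$, $\omega=e^{2\pi i/n}$, $\Lambda=\mathbb Z+\tau\mathbb Z$ and $[u]=\vartheta_1(\pi u|\tau)$. Throughout, the crossing parameter $\gamma$ has infinite order:
$$
k\gamma\notin\Lambda,\qquad k=1,2,\dots \tag{2.1}
$$
Let $\Theta_k$ be the $k$-dimensional space of entire functions with the multipliers of $[u]^k$. Its elements are the multiples of products $\prod_{l=1}^k[u-a_l]$ with $\sum a_l=0$.

Let $V=\mathbb C^n$ have the basis $e_m=e_{m+n}$, where $m\in\mathbb Z+n/2$. Put
$$
ge_m=e^{2\pi im/n}e_m,\qquad he_m=-e_{m-1},\qquad v(t)=\sum_{m\in\mathbb Z+n/2}e^{\pi i\tau m^2/n+2\pi im(t+1/2)}\,e_m. \tag{2.2}
$$
Then $hg=\omega gh$, $g^n=h^n=(-1)^n$, and
$$
v(t+1/n)=g\,v(t),\qquad v(t+\tau/n)=e^{-\pi i(2t+\tau/n)}h\,v(t). \tag{2.3}
$$
The components of $v$ form a basis of $\Theta_n$. We identify $V^*$ with $\Theta_n$ by writing $E(v(t))=E(t)$.

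Belavin's $R$-matrix is
$$
R(u)=\frac{[\gamma]}n\sum_{k,l=0}^{n-1}e^{-2\pi ilu/n}\frac{[u+c_{kl}]}{[c_{kl}]}\,g^kh^l\otimes(g^kh^l)^{-1},\qquad c_{kl}=\frac{\gamma-k-l\tau}n. \tag{2.4}
$$
It satisfies the Yang–Baxter equation and $R_{12}(u)R_{21}(-u)=[\gamma+u][\gamma-u]$ [3, 16], and it commutes with $g\otimes g$ and $h\otimes h$. It is the only entire matrix function such that
$$
R(0)=[\gamma]P,\qquad R(u+1)=-g_1R(u)g_1^{-1},\qquad R(u+\tau)=-e^{-\pi i(2u+2\gamma/n+\tau)}h_1R(u)h_1^{-1}, \tag{2.5}
$$
where $P$ is the permutation.

We use its two-term form [6, 17]. With $\delta=t-s+(u-\gamma)/n$,
$$
R(u)\,v(s)\otimes v(t)=\frac{[u][\delta+\gamma]}{[\delta]}\,v\big(s+\tfrac\gamma n\big)\otimes v\big(t-\tfrac\gamma n\big)+\frac{[\gamma][\delta-u]}{[\delta]}\,v\big(t+\tfrac un\big)\otimes v\big(s-\tfrac un\big). \tag{2.6}
$$
To check the conventions, note that the right side has the multipliers of $\Theta_n$ in $s$ and $t$ and has no pole at $\delta=0$. It therefore defines a matrix, and this matrix satisfies (2.5) by (2.3).

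It follows from (2.6) that $R(-\gamma)$ has image $\wedge^2V$ and that $R(\gamma)$ annihilates $\wedge^2V$.

### 2.2 Commuting transfer matrices

Take inhomogeneities $x=(x_1,\dots,x_N)$. After a shift of $u$ we may assume $\sum x_j=0$. Set
$$
M_0(u)=R_{01}(u-x_1)\cdots R_{0N}(u-x_N),\qquad \phi(u)=\prod_{j=1}^N[u-x_j]\in\Theta_N .
$$
By the Yang–Baxter equation, the following product over $j$ auxiliary spaces preserves their antisymmetric part $\wedge^jV$:
$$
M^{(j)}(u)=\frac{M_1(u)M_2(u-\gamma)\cdots M_j(u-(j-1)\gamma)}{\phi(u-\gamma)\cdots\phi(u-(j-1)\gamma)},\qquad T_j(u)=\operatorname{tr}_{\wedge^jV}M^{(j)}(u). \tag{2.7}
$$
We also put $M^{(0)}=T_0=\phi$. The usual transfer matrix is $T_1$, and all the $T_j(u)$ commute by the fusion procedure [16].

The denominator in (2.7) cancels site by site, because $R_{ac}(\gamma)P_{bc}=P_{bc}R_{ab}(\gamma)$ vanishes on tensors antisymmetric in $a,b$. Hence $T_j$ is entire, and (2.5) gives
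$$
T_j(u+1)=(-1)^NT_j(u),\qquad T_j(u+\tau)=(-1)^Ne^{-\pi iN(2u+2j\gamma/n+\tau)}T_j(u). \tag{2.8}
$$
The quantum determinant, which we verify in Sect. 3.4, is
$$
T_n(u)=\phi(u+\gamma). \tag{2.9}
$$

### 2.3 Symmetry sectors

Write
$$
d=\gcd(n,N),\qquad n=d\nu,\qquad N=dr .
$$
The transfer matrices commute with $\mathbf g=g^{\otimes N}$ and $\mathbf h=h^{\otimes N}$. The commutator $\omega^N$ of these two operators is a primitive $\nu$-th root of unity. So all their irreducible modules have dimension $\nu$, and $\mathbf g^\nu,\mathbf h^\nu$ are central.

For $\chi=(\alpha,\beta)$ let $\mathcal V_\chi\subset V^{\otimes N}$ be the sector where $\mathbf g^\nu=\alpha^{-1}$ and $\mathbf h^\nu=\beta^{-1}$. Call $\chi$ *admissible* if
$$
\alpha^d=\beta^d=(-1)^{nN}. \tag{2.10}
$$
The one-site operators $g_1,h_1$ permute the $d^2$ admissible sectors transitively. Each therefore has dimension $n^N/d^2$.

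## 3. Factorization and functional relations

### 3.1 An $L$-operator with two rapidities

The face spins are $n$-tuples $a=(a_1,\dots,a_n)$ with zero sum. Let $\epsilon_i$ be the $n$-tuple with entries $\delta_{il}-1/n$. Define covectors $\bar v_i(a,y)\in\Theta_n$ by
$$
\bar v_i(a,y)(t)=\Big[a_i-t+y-\frac yn\Big]\prod_{l\ne i}\frac{[t-a_l+y/n]}{[a_i-a_l]},\qquad\text{so that}\qquad \bar v_i(a,y)\,v\Big(a_l-\frac yn\Big)=[y]\,\delta_{il}. \tag{3.1}
$$
On $V$-valued functions of $a$ set
$$
\big(L(y,y')f\big)(a)=\sum_{i=1}^nv\Big(a_i-\frac{y'}n\Big)\;\bar v_i(a,y)\,f(a+\gamma\epsilon_i). \tag{3.2}
$$
This operator is due to Sklyanin for $n=2$ and to Hasegawa for general $n$ [18].

It has the structure exploited in [15]. One factor contains only $y$ and the other only $y'$. Moreover, contracting the factors of two neighbouring operators gives, by (3.1), a product of weights each depending on two spin components.

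On functions independent of $a$ we have $L(y,y)=[y]$. For a whole row put
$$
\mathbf L(y,y')=L_1(y-x_1,y'-x_1)\cdots L_N(y-x_N,y'-x_N).
$$

### 3.2 Moving one rapidity

Let $E_a(t)=\prod_l[t-a_l]\in V^*$. Apply $E_a$ to the first factor in (2.6) and take $t=a_i-u/n$. The second term vanishes, and the first gives, for every $w\in V$,
$$
(E_a\otimes1)\,R(u)\Big(w\otimes v\big(a_i-\tfrac un\big)\Big)=[u]\;E_{a+\gamma\epsilon_i}(w)\;v\big(a_i-\tfrac{u+\gamma}n\big). \tag{3.3}
$$
This is a form of Baxter's propagation through a vertex.

Let $\mu$ send $w\otimes f$ to the function $a\mapsto E_a(w)f(a)$. The vector $v(a_i-u/n)$ in (3.3) is the $y'$-dependent factor of (3.2). Using (3.3) at each site we therefore get
$$
\mu\,M_0(y')\,\mathbf L(y,y')=\phi(y')\,\mathbf L(y,y'+\gamma)\,\mu . \tag{3.4}
$$
Thus an ordinary row of the vertex model shifts $y'$ and leaves $y$ unchanged.

### 3.3 Finite-dimensional reductions

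Let $\mathcal F_k$ be the span of products of $k$ functions $a\mapsto E_a(w)$. Every covector is proportional to some $E_a$, so $\mathcal F_k\cong\operatorname{Sym}^kV$. By (3.4) and induction, $\mathbf L(y,y+k\gamma)$ preserves $\mathcal F_k\otimes V^{\otimes N}$. Define
$$
\mathbf T(y,y+k\gamma)=\operatorname{tr}_{\mathcal F_k}\mathbf L(y,y+k\gamma),\qquad k\ge0, \tag{3.5}
$$
and set it to zero for $-n<k<0$. By (3.2) these matrices are *entire* in $y$. Also $\mathbf T(y,y)=\phi(y)$.

For $k\ge1$ consider the exact Koszul complex with terms $\wedge^jV\otimes\mathcal F_{k-j}$. Its differential $\partial$ applies $\mu$ to the last tensor factor. Put
$$
u=y+(k-1)\gamma,\qquad K_j=M^{(j)}(u)\,\mathbf L(y,u+\gamma-j\gamma).
$$
Relation (3.4) says that $\partial K_j=K_{j-1}\partial$. The alternating sum of auxiliary traces must then vanish:
$$
\sum_{j=0}^n(-1)^j\,T_j\big(y+(k-1)\gamma\big)\,\mathbf T\big(y,y+(k-j)\gamma\big)=0,\qquad k\ge1. \tag{3.6}
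$$
In particular, the matrices (3.5) belong to the algebra generated by the $T_j$. In the second rapidity they solve Baxter's equation of order $n$,
$$
\sum_{j=0}^n(-1)^j\,T_j(u)\,Q(u+\gamma-j\gamma)=0. \tag{3.7}
$$

### 3.4 A product solution

The $y'$-dependent half of a row solves (3.7) on its own, provided the row closes.

Start from $a_l=\big(l-\frac{n+1}2\big)N\gamma/n$ and make $N$ steps $\gamma\epsilon_1$. The result is a cyclic permutation of $a$, so the covector $E_a$ returns to itself. This works for every $N$. The corresponding vector is
$$
\Omega(u)=\bigotimes_{j=1}^Nv(w_j),\qquad nw_j=x_j-u+(n-1)\Big(j-1-\frac N2\Big)\gamma . \tag{3.8}
$$
By (3.3), $E_aM_0(u)\Omega(u)=\phi(u)\,\Omega(u+\gamma)E_a$.

Contraction with $E_a\ne0$ makes the spaces $\wedge^jV$ an exact complex, and the maps $M^{(j)}(u)\Omega(u+\gamma-j\gamma)$ commute with its differential. Taking traces as before, we find that $\Omega$ solves (3.7).

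For $N=1$ the $T_j$ are scalars by symmetry. The determinant of $v(t_1),\dots,v(t_n)$ is a non-zero multiple of $[\sum t_l]\prod_{l<m}[t_l-t_m]$. Hence $\det\big(\Omega(u),\dots,\Omega(u-(n-1)\gamma)\big)$ is a non-zero multiple of $[u]$, and (3.7) gives $T_n(u)=[u+\gamma]$. On $\wedge^nV$ the operator $M^{(n)}$ is the product of its one-site versions, which proves (2.9).

## 4. The Wronskian equation

### 4.1 The space of $Q$-functions

Define two operators on entire functions,
$$
(Af)(u)=f(u+1),\qquad (Bf)(u)=e^{\pi i\frac Nn(2u+(n-1)\gamma+\tau)}f(u+\tau). \tag{4.1}
$$
They satisfy $AB=\omega^NBA$. By (2.8) they preserve the solutions of (3.7), and by (2.3)
$$
A\Omega=\mathbf g^{-1}\Omega,\qquad B\Omega=\mathbf h^{-1}\Omega . \tag{4.2}
$$

For any $\chi=(\alpha,\beta)\in(\mathbb C^*)^2$ let $H^0_\chi$ be the space of entire functions with $A^\nu\theta=\alpha\theta$ and $B^\nu\theta=\beta\theta$. These are theta functions of order $r\nu$ for the lattice $\nu\Lambda$. Put
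$$
H_\chi=\operatorname{span}\big\{u^k\theta^{(l)}(u):\ k,l\ge0,\ \theta\in H_\chi^0\big\}. \tag{4.3}
$$
Let $X_\chi(s)$ be the set of subspaces of $H_\chi$ of dimension $s\nu$ that are invariant under $A$ and $B$. We write $X_\chi=X_\chi(d)$ for those of dimension $n$.

The following two facts are proved in Appendix A.

**(a)** *The space $H_\chi$ is the whole generalized eigenspace of $(A^\nu,B^\nu)$ with eigenvalue $\chi$. The set $X_\chi(s)$ is an irreducible projective variety of dimension $rs-1$. The degree $D$ of $X_\chi$ in its Plücker embedding depends only on $n$ and $N$.*

**(b)** *Let $H$ be the sum of the $H_\chi$ with admissible $\chi$. Elements of $H$ that are linearly independent over $\mathbb C$ are independent over the field of meromorphic functions with period $n\gamma$.*

Let $\chi$ be admissible and $U\in X_\chi$. Arrange a basis of $U$ in a column $Q(u)$ and put
$$
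t_j(u)=\det\big(Q(u+\gamma-l\gamma)\big)_{0\le l\le n,\ l\ne j},\qquad j=0,\dots,n. \tag{4.4}
$$
Then $U$ solves (3.7) with coefficients $t_j$.

The function $t_0$ is the discrete Wronskian of $U$. A Wronskian vanishes identically only if the functions are dependent over the $\gamma$-periodic functions, so $t_0\ne0$ by (b).

On $U$ we have $\det A=(-1)^{n-d}\alpha^d$, and similarly for $B$. Since $n-d+nN\equiv N\pmod 2$, admissibility is equivalent to $\det A=\det B=(-1)^N$. Thus $t_0\in\Theta_N$, and the $t_j$ have the multipliers (2.8).

The coefficients of $t_0$ are linear in the Plücker coordinates of $U$ and have no common zero. Since $\dim X_\chi=N-1$, the Wronskian defines a finite surjective map of degree $D$,
$$
X_\chi\longrightarrow\mathbb P(\Theta_N). \tag{4.5}
$$

### 4.2 The main result

The equation that describes the spectrum is
$$
\det\big(Q(u),Q(u-\gamma),\dots,Q(u-(n-1)\gamma)\big)=\phi(u). \tag{4.6}
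$$
A *solution* is a space $U\in X_\chi$ having a basis that satisfies (4.6). Its *multiplicity* is the number of nearby solutions when $\phi$ is replaced by a generic nearby element of $\Theta_N$.

**Theorem.** *Assume (2.1). Let $N\ge1$, let $x$ be arbitrary with $\sum x_j=0$, and let $\chi$ be admissible.*

1. *Formula (4.4) is a bijection from the solutions $U\in X_\chi$ of (4.6) to the joint eigenvalues of $T_0,\dots,T_n$ in $\mathcal V_\chi$. Different sectors have no joint eigenvalue in common.*
2. *The algebraic multiplicity of an eigenvalue is $\nu$ times the multiplicity of the solution. There are $n^{N-1}/d$ solutions counted with multiplicity, and for generic $x$ they are all simple.*
3. *For the homogeneous chain $x=0$, the eigenspace has dimension exactly $\nu$ whenever $U$ is a smooth point of $X_\chi$. This is always the case if $\gcd(n,N)=1$.*

## 5. Completeness

### 5.1 The spectral variety

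Regard a joint eigenvalue as a point $\sigma=(t_0:\dots:t_n)$ in the projective space of tuples with multipliers (2.8). The spectrum, counted with multiplicities, varies continuously with $x$.

In each sector the spectrum depends only on the class of $\phi$ in $\mathbb P(\Theta_N)$. Indeed, two choices of $x$ with proportional $\phi$ differ by a permutation and by lattice shifts with zero sum.

- By (2.5), such shifts conjugate $T_j/\phi$ by a product of one-site matrices $g^kh^l$, and this product commutes with $\mathbf g$ and $\mathbf h$.
- For generic $x$ a permutation conjugates $T_j$ by invertible matrices $PR$, which also commute with $\mathbf g$ and $\mathbf h$. The remaining $x$ follow by continuity.

Let $\Sigma_\chi$ be the set of joint eigenvalues in $\mathcal V_\chi$ for all $x$, and let $\Sigma=\bigcup\Sigma_\chi$. These sets are projective varieties, and so is the set of eigenvalues of multiplicity at least $k$.

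To see this, note that $t$ has multiplicity at least $k$ exactly when, for every linear form $\ell$ on tuples, $\ell(t)$ is a root of order at least $k$ of the characteristic polynomial of $\ell(T)$. These are analytic conditions on $(x,t)$. Modulo the lattice shifts above, $x$ ranges over a compact torus. The claim follows from the theorems of Remmert and Chow.

### 5.2 From eigenvalues to solutions

For admissible $\chi$ and $m\in\mathbb Z/n\mathbb Z$, let $Y_{\chi,m}$ be the image of $X_\chi$ under $U\mapsto(\omega^{jm}t_j)_{j=0}^n$, with $t_j$ as in (4.4). The equation with these coefficients is solved by $e^{2\pi imu/(n\gamma)}U$. Write $Y_\chi=Y_{\chi,0}$.

**(c)** *Suppose that $\sigma\in Y_{\chi',m}$ comes from $U$, and that its equation has a non-zero solution $f\in H_\chi$ with $\chi$ admissible. Then $m=0$, $f\in U$ and $\chi'=\chi$.*

Indeed, Cramer's rule gives $f=\sum c_if_i$, where the $f_i$ form a basis of $U$ and $c_i(u+\gamma)=\omega^mc_i(u)$. By (b), $f$ lies in $U$ and the $c_i$ are constants. They are not all zero, so $\omega^m=1$.

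It follows from (c) that each map $X_\chi\to Y_{\chi,m}$ is injective and that the sets $Y_{\chi,m}$ are disjoint.

The next two statements are proved in Appendices B and C. The first rests on the fact that the two-rapidity transfer matrices (3.5) are entire.

**(d)** *For every $\sigma\in\Sigma$, Baxter's equation has an $n$-dimensional space $U$ of entire solutions, invariant under $A$ and $B$, whose Wronskian is $e^{2\pi imu/\gamma}\phi(u)$ for some $m\in\mathbb Z$.*

**(e)** *There are only countably many $\chi\in(\mathbb C^*)^2$ such that, for some $\sigma\in\Sigma$, Baxter's equation has a non-zero solution in $H_\chi^0$.*

Decompose the space in (d) into generalized eigenspaces of $(A^\nu,B^\nu)$:
$$
U=U_1\oplus\dots\oplus U_p,\qquad U_i\in X_{\chi_i}(s_i),\qquad \sum s_i=d .
$$
Each $U_i$ contains a non-zero element of $H^0_{\chi_i}$. So by (e) the data $(m,\chi_i,s_i)$ take countably many values.

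For fixed data, $\phi$ is determined up to a factor by a point of $\prod X_{\chi_i}(s_i)$. By (a) this variety has dimension
$$
\sum_i(rs_i-1)=N-p .
$$
But $\phi$ ranges over a projective space of dimension $N-1$. Hence, for $\phi$ outside a set of measure zero, every eigenvalue has $p=1$.

When $p=1$, the space $e^{-2\pi imu/(n\gamma)}U$ lies in a single $H_\chi$, and its Wronskian is proportional to $\phi\in\Theta_N$. So this $\chi$ is admissible and $\sigma\in Y_{\chi,m}$. The sets $Y_{\chi,m}$ are compact and the spectrum is continuous. We conclude that
$$
\Sigma\subset\bigcup_{\chi,m}Y_{\chi,m}. \tag{5.1}
$$

### 5.3 From solutions to eigenvalues

Let $\Omega_\chi$ be the projection of (3.8) to $\mathcal V_\chi$. As $x$ and $u$ vary, the $w_j$ take all values, so the vectors $\Omega$ span $V^{\otimes N}$. Thus for generic $x$ the function $\Omega_\chi(u)$ is a non-zero solution of (3.7). By (4.2) its components lie in $H_\chi^0$.

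Choose a full flag in $\mathcal V_\chi$ invariant under all $T_j$. Take its first member containing all values of $\Omega_\chi$, and pass to the quotient by the preceding member. This gives a non-zero scalar solution in $H_\chi^0$ for some eigenvalue $\sigma\in\Sigma_\chi$. By (5.1) and (c), $\sigma\in Y_\chi$.

The variety $Y_\chi\cap\Sigma_\chi$ therefore has a point over generic $\phi$, so it has dimension $N-1$. Since $Y_\chi$ is irreducible of the same dimension,
$$
Y_\chi\subset\Sigma_\chi . \tag{5.2}
$$

### 5.4 Counting

In Appendix D we apply (5.1) and (5.2) at one convenient value of $(\tau,\gamma)$ and find
$$
D=n^{N-1}/d. \tag{5.3}
$$
By (a) this holds for all $\tau$ and $\gamma$.

For generic $\phi$, (5.2) now supplies $D$ distinct eigenvalues in $\mathcal V_\chi$, each of multiplicity at least $\nu$. Since
$$
\nu D=n^N/d^2=\dim\mathcal V_\chi,
$$
there are no other eigenvalues and each multiplicity equals $\nu$. Each generalized eigenspace is then irreducible under $\mathbf g,\mathbf h$, so the $T_j$ are diagonalizable for generic $x$.

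Finally let generic $\phi$ tend to an arbitrary one. Continuity of the spectrum, finiteness of (4.5) and the injectivity and disjointness from (c) give parts 1 and 2 of the Theorem.

## 6. $\mathbf Q$-operators and the Bethe ansatz

### 6.1 Independent rapidities

By Appendix A, all spaces $U$ lie in the span of the functions (4.3) with $k+l<d$ and admissible $\chi$. Let $K$ be the dimension of this span. Its Wronskian is non-zero by (b). Hence there are scalar meromorphic functions $c_k$, independent of $x$, such that
$$
f(y')=\sum_{k=0}^{K-1}c_k(y,y')f(y+k\gamma)
$$
for every $f$ in it. For independent $y,y'$ define
$$
\mathbf T(y,y')=\sum_{k=0}^{K-1}c_k(y,y')\,\mathbf T(y,y+k\gamma). \tag{6.1}
$$
The eigenvalues of this operator are
$$
t(y,y')=\det\big(Q(y'),Q(y-\gamma),\dots,Q(y-(n-1)\gamma)\big)=\overline Q(y)\cdot Q(y'), \tag{6.2}
$$
where $\overline Q$ is the row of cofactors. Indeed, for $y'=y+k\gamma$ the determinant obeys the recurrence (3.6) with the same initial values as (3.5). It is linear in $Q(y')$, so (6.1) extends the equality to all $y'$.

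Formula (6.2) is the elliptic counterpart of the factorization in [15]. It shows that (6.1) extends (3.5), is entire in both arguments, and solves (3.7) in $y'$. These properties hold first for generic $x$, where the matrices are diagonalizable, and then for all $x$ by continuity.

Thus, if $\phi(y)\ne0$, the matrix $\mathbf Q(u)=\mathbf T(y,u)/\phi(y)$ is a $\mathbf Q$-operator. It belongs to the commuting family, solves (3.7), and equals the identity at $u=y$.

### 6.2 Nested form

Choose a basis $f_1,\dots,f_n$ of $U$ in which $A^\nu$ and $B^\nu$ are triangular, normalized by (4.6). Put
$$
q_k(u)=\det\big(f_i(u-l\gamma)\big)_{1\le i\le k,\ 0\le l<k},\qquad q_0=1,\quad q_n=\phi .
$$
Each $q_k$ is a theta function for the lattice $\nu\Lambda$. The standard factorization of a difference operator into first-order factors gives
$$
t_1(u)=\phi(u)\sum_{k=1}^n\frac{q_k(u+\gamma)\,q_{k-1}(u-\gamma)}{q_k(u)\,q_{k-1}(u)}. \tag{6.3}
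$$
Cancellation of the poles in (6.3) yields the nested Bethe equations.

If $n$ divides $N$, then $q_k$ has $kN/n$ zeros modulo $\Lambda$, and
$$
q_k(u+1)=\alpha^kq_k(u),\qquad q_k(u+\tau)=\beta^ke^{-\pi ikr(2u+(n-k)\gamma+\tau)}q_k(u).
$$
These relations fix the sum of the roots at each level in terms of the sector. Every eigenvalue therefore has the Bethe form. Equation (4.6) also covers the solutions with coinciding or singular roots.

## 7. The homogeneous chain

We prove part 3 of the Theorem by a commutative algebra argument in the spirit of [1]. Write $\mathcal V_\chi=\mathbb C^\nu\otimes W$, with $\mathbf g,\mathbf h$ acting on the first factor and the $T_j$ on $W$.

The matrices $PR(u)/[\gamma+u]$, taken at differences of neighbouring inhomogeneities, are holomorphic near $x=0$ and equal the identity there. Combined with permutations of the $x_j$, they define an action of $S_N$ on $W$-valued germs, and this action commutes with the $T_j$.

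Averaging constant vectors gives an invariant frame. In it the entries of the $T_j$ are symmetric in $x$, so they belong to the local ring $\mathcal O$ of $\mathbb P(\Theta_N)$ at $[u]^N$. We obtain a free $\mathcal O$-module $\mathcal M$ with fibre $W$.

For generic $\phi$ the $T_j$ are diagonalizable with spectrum in $Y_\chi$. Their coefficients therefore satisfy all equations of $Y_\chi$, and $\mathcal M$ is a sum of modules over the local rings of $Y_\chi$ at the solutions. Moreover $Y_\chi\cong X_\chi$: by (c), $U$ is recovered from $\sigma$ as the kernel of a linear map of constant rank.

Let $U$ be a smooth point, with local ring $\mathcal O_U$ of dimension $N-1$. The corresponding summand of $\mathcal M$ is free over $\mathcal O$, so it has depth $N-1$. By the Auslander–Buchsbaum formula it is free over $\mathcal O_U$, and by part 2 its rank is one.

The generalized eigenspace in $W$ is thus the regular representation of $\mathcal O_U/\mathfrak m\mathcal O_U$, where $\mathfrak m$ is the maximal ideal of $\mathcal O$. This algebra is a complete intersection, so its socle is one-dimensional. The socle is the joint eigenspace in $W$, which proves the claim.

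If $d=1$, then $X_\chi=\mathbb P^{N-1}$ by Appendix A, and every point is smooth.

## 8. Conclusion

The spectrum of the periodic Belavin model is given by the single equation (4.6). The factorized $L$-operator supplied the two model-specific inputs of the proof, the entire transfer matrices (3.5) and the product solution (3.8). Compactness of the space of inhomogeneities and irreducibility of $X_\chi$ did the rest.

Two questions are not settled here. We have excluded crossing parameters of finite order, where statements (b) and (e) can fail. For $\gcd(n,N)>1$ we have found the algebraic multiplicities at singular points of $X_\chi$, but not the dimensions of the eigenspaces there.

## Appendix A. Theta functions with polynomial coefficients

### A.1 Proof of (a)

Consider the map
$$
\mathbb C[\xi,\eta]\otimes H^0_\chi\to H_\chi,\qquad \xi^k\eta^l\otimes\theta\mapsto u^k\theta^{(l)} .
$$
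Under it, $A$ and $B$ correspond to their actions on $H_\chi^0$ combined with translations of $(\xi,\eta)$ by the independent vectors $(1,0)$ and $(\tau,-2\pi iN/n)$. Hence
$$
\Delta_1=\alpha^{-1}A^\nu-1,\qquad \Delta_2=\beta^{-1}B^\nu-1
$$
act on the source as finite differences in two independent directions.

A non-zero kernel would be invariant under $\Delta_1,\Delta_2$, and would therefore contain some $1\otimes\theta\ne0$. This is impossible, so the map is injective.

Let $G_k$ be the space of entire functions killed by all monomials of degree $k+1$ in $\Delta_1,\Delta_2$. The monomials of degree $k$ embed $G_k/G_{k-1}$ into $(H_\chi^0)^{k+1}$. By comparison of dimensions, $G_k$ is the image of the polynomials of degree at most $k$. So $H_\chi$ is the whole generalized eigenspace.

As a module over $A,B$ we have $H_\chi^0=\mathbb C^\nu\otimes\mathbb C^r$, with an irreducible action on the first factor. An invariant subspace of $H_\chi$ is preserved by $\log(1+\Delta_i)$, hence by all translations of $(\xi,\eta)$, and hence by the action on $\mathbb C^\nu$ alone.

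The points of $X_\chi(s)$ are therefore the spaces $\mathbb C^\nu\otimes U'$, where $U'\subset\mathbb C[\xi,\eta]^r$ has dimension $s$ and is closed under $\partial_\xi,\partial_\eta$. The elements of such a $U'$ have degree less than $s$.

Dually, $U'$ is a quotient of length $s$ of the free module $\mathbb C[[\partial_\xi,\partial_\eta]]^r$. The variety of these quotients is the punctual Quot scheme. By a theorem of Ellingsrud and Lehn, and of Baranovsky [19], it is irreducible of dimension $rs-1$. For $s=1$ it is $\mathbb P^{r-1}$.

The Plücker bundle of $X_\chi(s)$ is the $\nu$-th power of that of the Quot scheme. Hence $D$ depends only on $n$ and $N$.

### A.2 Proof of (b)

The operators $A^{2n},B^{2n}$ commute and are locally unipotent on $H$. It is enough to treat a basis $f_1,f_2,\dots$ of a finite-dimensional invariant subspace in which both are triangular.

Suppose $k$ is minimal such that $f_k=\sum_{i<k}c_if_i$ with $n\gamma$-periodic meromorphic $c_i$. Let $i$ be the largest index with $c_i$ non-constant. Apply $A^{2n}$ or $B^{2n}$ and compare the coefficients of $f_i$. This shows that $c_i(u+2n)-c_i(u)$ and $c_i(u+2n\tau)-c_i(u)$ are constants.

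Thus $c_i'$ has the periods $2n$, $2n\tau$ and $n\gamma$, and it is constant by (2.1). Then $c_i$ is linear and periodic, hence constant. This is a contradiction.

## Appendix B. Entire solutions of Baxter's equation

We prove (d). For the general analytic theory of difference equations with elliptic coefficients see [20]. Fix a joint eigenvalue and consider sequences of meromorphic functions satisfying
$$
\sum_{j=0}^n(-1)^jt_j\big(y+(k-1)\gamma\big)\,f_{k-j}(y)=0,\qquad k\in\mathbb Z. \tag{B.1}
$$
Call $(f_k,\dots,f_{k-n+1})$ the $k$-th window. Any window determines the sequence. By (2.9), the passage from window $l$ to window $k$ has determinant $\phi(y+k\gamma)/\phi(y+l\gamma)$.

### B.1 Absence of singularities

We claim that if $\phi(y_0+k\gamma)\ne0$ and the $k$-th window is holomorphic at $y_0$, then the whole sequence is holomorphic at $y_0$.

By (2.1), $\phi(y_0+l\gamma)$ vanishes for only finitely many integers $l$. Suppose first that $k=k_0$ lies below all of them. The earlier terms are then holomorphic by (B.1).

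For the later terms, let $l=k_0-n+1,\dots,k_0$. Consider the sequence whose $i$-th term is the eigenvalue $t(y+l\gamma,y+i\gamma)$ of (3.5) for $i\ge l$, and is zero for $i<l$. These $n$ sequences consist of entire functions. By (3.6) they satisfy all equations (B.1) with index greater than $k_0$.

Their $k_0$-th windows form a triangular matrix with diagonal entries $\phi(y+l\gamma)$, which is invertible at $y_0$. So from that window on, our sequence is a combination of them with coefficients holomorphic at $y_0$. This proves the claim for $k_0$.

It follows that the passage from window $k_0$ to any window $k$ is holomorphic at $y_0$. If $\phi(y_0+k\gamma)\ne0$, its determinant does not vanish there, so its inverse is holomorphic too. This proves the claim in general.

### B.2 A translation-invariant bundle

By B.1, the holomorphic solutions of (B.1) are the sections of a rank $n$ vector bundle $\mathcal E$ on $\mathbb C$. The operators $A,B$ act on sections by (4.1), with $u=y+k\gamma$ in the multiplier of the $k$-th term. They commute with
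$$
(Cf)_k(y)=f_{k-1}(y+\gamma).
$$
A section fixed by $C$ has the form $f_k(y)=Q(y+k\gamma)$, where $Q$ is an entire solution of Baxter's equation.

Using $A^n$ and $B^n$, the bundle descends to $\mathbb C/n\Lambda$, and $C$ identifies it with its translate by $\gamma$. By uniqueness of the decomposition into indecomposables, translation by some positive multiple of $\gamma$ fixes the class of each summand, and hence of its determinant. By (2.1), every summand has degree zero.

By Atiyah's classification [21], an indecomposable bundle of degree zero is given by the multiplier $1$ along the first period and a constant Jordan block along the second. So $\mathcal E$ has a global frame $F=(F_1,\dots,F_n)$ with
$$
A^nF=F,\qquad B^nF=FJ,
$$
where $J$ is constant. After multiplying blocks of $F$ by powers of $e^{2\pi iy/n}$, we may assume that no ratio of eigenvalues of $J$ equals $e^{2\pi ik\tau}$ with an integer $k\ne0$.

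Let $S$ be one of $A,B,C$, and write $SF=F\,S(y)$. Then
$$
S(y+n)=S(y),\qquad JS(y+n\tau)=S(y)J .
$$
The Fourier coefficients obey $e^{2\pi ik\tau}JS_k=S_kJ$, so $S_k=0$ for $k\ne0$. Thus $A,B,C$ act on the frame by constant matrices.

Write the matrix of $C$ as $e^{\gamma Z}$, with $Z$ a polynomial in that matrix. The frame $Fe^{-yZ}$ is fixed by $C$, and its span is invariant under $A$ and $B$. It gives the required space $U$, with non-zero Wronskian.

The ratio of this Wronskian to $\phi$ is $\gamma$-periodic and has constant multipliers along $\Lambda$. Its logarithmic derivative is therefore constant, and the ratio is a multiple of $e^{2\pi imu/\gamma}$.

## Appendix C. Rigidity of the multipliers

We prove (e). Every space $H_\chi^0$ consists of the functions $e^{\kappa u}\theta(u+\xi)$ with $\theta\in H^0_{(1,1)}$, for suitable $\kappa,\xi\in\mathbb C$. With $c=e^{-\kappa\gamma}$, Baxter's equation for such a function reads
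$$
\sum_{j=0}^n(-c)^j\,t_j(u)\,\theta(u+\xi+\gamma-j\gamma)=0. \tag{C.1}
$$
Let $\mathcal Z\subset\mathbb C\times\mathbb C^*$ be the set of $(\xi,c)$ for which (C.1) holds with some $\sigma\in\Sigma$ and some $\theta\ne0$. The pair $(\sigma,\theta)$ ranges over the compact variety $\Sigma\times\mathbb P(H^0_{(1,1)})$. So $\mathcal Z$ is a closed analytic set by Remmert's theorem.

The coefficients of $c^0$ and $c^n$ in (C.1) never vanish identically in $u$. By compactness, $c$ stays away from $0$ and $\infty$ on $\mathcal Z$ as long as $\xi$ is bounded.

The set $\mathcal Z$ is invariant under
$$
(\xi,c)\mapsto(\xi+\nu,c),\qquad (\xi,c)\mapsto(\xi+\nu\tau,\ e^{-2\pi ir\gamma}c).
$$
The quotient of $\mathbb C\times\mathbb C^*$ by these maps is a line bundle $\mathcal L$ over $\mathbb C/\nu\Lambda$ with its zero section removed. The image of $\mathcal Z$ in it is a compact analytic set, necessarily of dimension at most one.

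Suppose this image contained an irreducible curve. A compact curve cannot lie in a fibre $\mathbb C^*$, so it would cover the base with some degree $k\ge1$. The product of its $k$ branches would be a nowhere vanishing holomorphic section of $\mathcal L^k$. But $\mathcal L^k$ is trivial only if $kr\gamma\in\Lambda$, contrary to (2.1).

The image is therefore finite. Hence $(\xi,\kappa)$, and with it $\chi$, takes countably many values.

## Appendix D. The degree of the Wronskian map

We prove (5.3). Choose real $\gamma$ such that $z=e^{2\pi i\gamma/n}$ is transcendental. Take $x=0$ and let $\tau\to i\infty$. For $0<\operatorname{Im}u<\operatorname{Im}\tau$ we have Kronecker's expansion
$$
\frac{[0]'\,[u+c]}{[u][c]}=2\pi i\sum_{m\in\mathbb Z}\frac{e^{2\pi imu}}{e^{2\pi i(c+m\tau)}-1}.
$$
Insert it in (2.4) at $u=\tau/2$. Only the terms with $l=m=0$ survive, and
$$
\frac{R(\tau/2)}{[\tau/2]}\longrightarrow\frac{2i\sin\pi\gamma}n\sum_{k=0}^{n-1}\frac{g^k\otimes g^{-k}}{z\omega^{-k}-1}.
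$$
The limit multiplies $e_m\otimes e_l$ by $e^{-\pi i\gamma}z^{\langle m-l\rangle}$, where $\langle\cdot\rangle\in\{0,\dots,n-1\}$ is the residue modulo $n$.

Consequently $e^{\pi iN\gamma}T_1(\tau/2)/\phi(\tau/2)$ tends to a diagonal matrix. Its entry on $e_{l_1}\otimes\dots\otimes e_{l_N}$ is
$$
\sum_{m\bmod n}z^{\langle m-l_1\rangle+\dots+\langle m-l_N\rangle}. \tag{D.1}
$$
This polynomial in $z$ has a constant term only for the $n$ states $e_l^{\otimes N}$, where it equals $\lambda=\sum_{k=0}^{n-1}z^{Nk}$. Since $z$ is transcendental, $\lambda$ has multiplicity exactly $n$, and no entry equals $\omega^m\lambda$ with $\omega^m\ne1$.

On the span of these $n$ states, $\mathbf g^\nu$ is a scalar and $\mathbf h^\nu$ has $d$ distinct eigenvalues. So the span splits into $d$ pieces of dimension $\nu$, lying in different sectors. The vector $e_{n/2}^{\otimes N}$ has a non-zero projection on each piece. By (2.2), the direction of $\Omega(n\tau/2)$ tends to that of $e_{n/2}^{\otimes N}$.

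For large $\operatorname{Im}\tau$, the spectral subspace belonging to the eigenvalues near $\lambda$ splits in the same way. Each piece is irreducible under $\mathbf g,\mathbf h$, so it carries a single joint eigenvalue $\sigma_\chi$. The projection of $\Omega$ on the piece is non-zero. Hence $\sigma_\chi\in Y_\chi$ by (5.1) and (c).

The sets $Y_\chi$ are disjoint, so these $d$ eigenvalues are distinct. It follows that:

- $\sigma_\chi$ has multiplicity exactly $\nu$ in $V^{\otimes N}$;
- for $m\ne0$, the corresponding point of $Y_{\chi,m}$ does not belong to $\Sigma$.

To reach the other sectors, take $x_j=k\tau(\delta_{j1}-1/N)$ with $0\le k<d$. After a shift of $u$, and up to scalar factors, this conjugates $T_1$ by $h_1^k$ and multiplies $\Omega$ by $h_1^k$. The operator $h_1$ changes the eigenvalue of $\mathbf g^\nu$ by a primitive $d$-th root of unity. So the two properties hold at some point of $Y_\chi$ for every admissible $\chi$.

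Fix such a large $\operatorname{Im}\tau$. By irreducibility, the sets $Y_{\chi,m}\cap\Sigma$ with $m\ne0$ have dimension less than $N-1$. So does the subset of $Y_\chi$ where the multiplicity exceeds $\nu$.

By (5.1) and (5.2), the spectrum for generic $\phi$ then consists of $d^2D$ eigenvalues of multiplicity $\nu$. Thus $n^N=d^2\nu D$, which is (5.3).

Equivalently, the punctual Quot scheme of rank $r$ and length $d$ has degree $d^{rd-2}$. For $r=1$ this agrees with Haiman's Hilbert function of the punctual Hilbert scheme [22].
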